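\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\Ph}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Kk}{\mathrm{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\AT}{\mathrm{A}\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Bott}{\operatorname{Bott}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\eps}{\varepsilon}

\newcounter{num}[section]
\renewcommand{\thenum}{\arabic{section}.\arabic{num}}
\newcommand{\num}{\par\medskip\refstepcounter{num}\noindent\thenum\ }
\newenvironment{stm}[1]{\noindent\textsc{#1:}\ \itshape}{\par\medskip}
\newenvironment{prf}[1][]{\noindent\textsc{Proof}#1:\ }{\hfill\rule[-.2ex]{.25em}{1.8ex}\par\medskip}

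\begin{document}

\title[Nonsimple $C^*$-algebras with real rank zero]{Classification of nonsimple $\Zh$-stable $C^*$-algebras with real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
We classify the separable $\Zh$-stable $C^*$-algebras with real rank zero, stable rank one and finite decomposition rank whose quotients satisfy the UCT. The ideal lattice is unrestricted, and the invariant is ideal-related $\KK$-theory together with the order and the scale on $\Kk_0$. We also prove an existence and a uniqueness theorem for $*$-homomorphisms, with no fullness assumption. The main tool is a localization theorem which applies to all unital separable $\Zh$-stable $C^*$-algebras: compatible isomorphisms after tensoring with the universal UHF algebra and with $\Oh_\infty$ can be glued to an isomorphism.
\end{abstract}

\maketitle

\section{Introduction}

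This paper is concerned with stably finite $C^*$-algebras of real rank zero, and with the $*$-homomorphisms between them, when simplicity is not assumed.

For simple algebras the picture is by now complete under the UCT. Lin \cite{Lin2} and Winter \cite{Wi1} classified those with real rank zero and finite decomposition rank. Ng and Winter \cite{NW} classified the embeddings of $C(X)$ into a simple nuclear $\Zh$-stable algebra of real rank zero, and raised the problem of passing to noncommutative domains. There is now an existence and uniqueness theorem for embeddings of any unital separable nuclear UCT algebra into a unital simple separable nuclear $\Zh$-stable algebra \cite{CGSTW}. The maps in these theorems are full, and their proofs depend on it. An error which is small in every tracial state is negligible in a simple algebra, but in general it may contain a whole ideal.

The classical results on nonsimple algebras of real rank zero start from an inductive limit decomposition with prescribed building blocks. Elliott \cite{El} treated limits of circle algebras ($\AT$ algebras). Dadarlat and Gong \cite{DG} allowed homogeneous algebras and dimension drop intervals, with ordered total $\Kk$-theory as the invariant. Their class is not closed under extensions, and An and Liu \cite{AL} showed that ordered total $\Kk$-theory is not a complete invariant for nuclear algebras with real rank zero and stable rank one. On the purely infinite side, by contrast, Kirchberg \cite{Ki} classified all separable nuclear $\Oh_\infty$-stable algebras by ideal-related $\KK$-theory; see Gabe \cite{Ga1}. Our first result is a stably finite counterpart of that theorem. Recall that the scale of $\Kk_0(A)$ is the set of classes of projections in $A$.

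\num\label{thm:iso}
\begin{stm}{Theorem}
Let $A$ and $B$ be separable $\Zh$-stable $C^*$-algebras with real rank zero, stable rank one and finite decomposition rank, all of whose quotients satisfy the UCT. Then $A\cong B$ if and only if there are a homeomorphism $X=\Prim A\cong\Prim B$ and an invertible element of $\KK(X;A,B)$ which induces an isomorphism $\Kk_0(A)\cong\Kk_0(B)$ of scaled ordered groups.
\end{stm}

Given the other hypotheses, $\Zh$-stability just means that there is no elementary subquotient \cite{RT}. The theorem covers every $\Zh$-stable approximately subhomogeneous algebra with real rank zero and stable rank one. If there are only finitely many ideals, finite decomposition rank may be replaced by nuclearity (see \ref{cor:classes}).

Theorem \ref{thm:iso} rests on a classification of $*$-homomorphisms. Let $\Q$ be the universal UHF algebra. Call a $*$-homomorphism $\beta:A\to B\otimes\Oh_\infty$ \emph{admissible} if, for every projection $p$ in a matrix algebra over $A$, the projection $\beta(p)$ is Murray--von Neumann equivalent to $q\otimes 1$ for some projection $q$ in a matrix algebra over $B$.

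\num\label{thm:hom}
\begin{stm}{Theorem}
Let $A$ be a unital separable $C^*$-algebra with real rank zero, stable rank one and finite decomposition rank, all of whose quotients satisfy the UCT. More generally, let $A$ be any unital $C^*$-algebra such that $A\otimes\Q$ is an $\AT$ algebra of real rank zero. Let $B$ be a unital separable $\Zh$-stable $C^*$-algebra of real rank zero.
\begin{enumerate}
\item[(i)] Unital $*$-homomorphisms $\phi,\psi:A\to B$ are approximately unitarily equivalent if and only if $\phi\otimes1,\psi\otimes1:A\to B\otimes\Oh_\infty$ are.
\item[(ii)] A unital $*$-homomorphism $\beta:A\to B\otimes\Oh_\infty$ is approximately unitarily equivalent to $\phi\otimes 1$ for some unital $*$-homomorphism $\phi:A\to B$ if and only if it is admissible.
\end{enumerate}
\end{stm}

The maps need not be full or injective, and $B$ need not be nuclear or finite. The theorem reduces their classification to that of maps into $B\otimes\Oh_\infty$, which is the subject of \cite{Ki,Ga1}.

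The link between $B$ and $B\otimes\Oh_\infty$ is the following result. It assumes neither nuclearity, nor the UCT, nor the existence of projections.

\num\label{thm:loc}
\begin{stm}{Theorem}
Let $A$ and $B$ be unital separable $C^*$-algebras, with $B$ $\Zh$-stable.
\begin{enumerate}
\item[(i)] Let $\alpha:A\to B\otimes\Q$ and $\beta:A\to B\otimes\Oh_\infty$ be unital $*$-homomorphisms which are asymptotically unitarily equivalent in $B\otimes\Q\otimes\Oh_\infty$. Then there is a unital $*$-homomorphism $\phi:A\to B$ such that $\phi\otimes1_\Q$ and $\phi\otimes1_{\Oh_\infty}$ are approximately unitarily equivalent to $\alpha$ and $\beta$, respectively.
\item[(ii)] Suppose $A$ is $\Zh$-stable as well. If there are isomorphisms $\alpha:A\otimes\Q\to B\otimes\Q$ and $\beta:A\otimes\Oh_\infty\to B\otimes\Oh_\infty$ such that $\alpha\otimes\id_{\Oh_\infty}$ and $\beta\otimes\id_\Q$ are asymptotically unitarily equivalent, then $A\cong B$.
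\end{enumerate}
\end{stm}

The model for this is Winter's localization theorem \cite{Wi2}, which glues isomorphisms over two UHF algebras of coprime type, and our intertwining argument follows his pattern. The new point is that one of the two algebras may be purely infinite, because the join of $\Q$ and $\Oh_\infty$ maps approximately into $\Zh$. All torsion phenomena are thereby handed over to Kirchberg's theorem, and the stably finite problem that remains is a rational one.

We prove Theorem \ref{thm:loc} in Section 1. In Section 2 we solve the rational problem by showing that $A\otimes\Q$ is an $\AT$ algebra. This uses a nonsimple form of Lin's tracial approximation, obtained by the geometric series argument of \cite{Wi1} and \cite[Section 2]{NW}. In Section 3 we use real rank zero to make the rational and the purely infinite solutions compatible. Section 4 contains the proof of Theorem \ref{thm:iso}. We do not remove the UCT; in particular, we do not settle the question in \cite{NW} whether all simple nuclear quasidiagonal algebras are AF-embeddable (see \cite{Sch} for that problem).

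\num\label{facts}
\textsc{Notation:} From now on $\Oh=\Oh_\infty$, with generators $s_1,s_2,\dots$. We write $B_\Q=B\otimes\Q$ and $B_\Oh=B\otimes\Oh$, and view both inside $B_{\Q\Oh}=B\otimes\Q\otimes\Oh$. We put $B_\infty=\prod_{\mathbb N}B/\bigoplus_{\mathbb N}B$, and $V(B)$ is the Murray--von Neumann semigroup. Unless the context indicates otherwise, $*$-homomorphisms between unital algebras are unital. Approximate unitary equivalence is denoted by $\approx$. A unitary $u$ \emph{carries $\phi$ to $\psi$ within $(\F,\eps)$} if $\|u\phi(a)u^*-\psi(a)\|<\eps$ for $a\in\F$. Constants implied by $O(\eps)$ are absolute. We use the following standard facts about unital separable algebras.
\begin{enumerate}
\item[(a)] Let $\mathcal D$ be $\Zh$, $\Q$ or $\Oh$. The flip on $\mathcal D\otimes\mathcal D$ is approximately inner. If $B$ is $\mathcal D$-stable (for instance, $B=\mathcal D$), then so are its corners, and there is an isomorphism $\lambda:B\otimes\mathcal D\to B$ with $\lambda(\,\cdot\otimes1)\approx\id_B$ \cite{TW}.
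\item[(b)] If $B$ is $\Q$-stable, $\Oh$-stable or of stable rank one, then $U(B)/U_0(B)=\Kk_1(B)$. If $B$ is $\Q$-stable, then $V(B)$ is uniquely divisible.
\item[(c)] If $B$ has real rank zero \cite{Lin1} or is $\Oh$-stable \cite{Ph2}, homotopic unitaries in $B$ are joined by a path of length at most $7$.
\item[(d)] If $B$ is $\Oh$-stable, every element of $\Kk_0(B)$ is the class of a projection in $B$, and full projections over $B$ with the same class are equivalent \cite{Cu}.
\end{enumerate}

\num\label{kirchberg}
We shall quote the purely infinite theory in the following form. Parts (a), (b) and (d) are contained in the main theorems of \cite{Ga1}. Part (c) combines the corresponding statement for $E$-theory \cite{DM} with the comparison of ideal-related $E$- and $\KK$-theory in \cite{Ga2}.

\smallskip
\begin{stm}{Theorem}
Let $A,B$ be separable, nuclear and $\Oh$-stable, with primitive ideal spaces identified with $X$. Let $f:A\to B$ be a $*$-homomorphism such that $f(I)$ generates the corresponding ideal of $B$, for each ideal $I$.
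\begin{enumerate}
\item[(a)] If $A,B$ are stable, each invertible element of $\KK(X;A,B)$ is induced by an isomorphism.
\item[(b)] If $A,B,f$ are unital and $f$ is invertible in $\KK(X;A,B)$, then $f$ is approximately unitarily equivalent to an isomorphism.
\item[(c)] If $f$ restricts to a $\KK$-equivalence between each pair of corresponding ideals, it is invertible in $\KK(X;A,B)$.
\item[(d)] Two full unital $*$-homomorphisms from a separable nuclear $C^*$-algebra to a unital $\Oh$-stable $C^*$-algebra are approximately unitarily equivalent if they have the same $\KK$-class.
\end{enumerate}
\end{stm}

\section{The localization theorem}

\num\label{fock}
The join of $\Q$ and $\Oh$ is
\[
\Ph=\{f\in C([0,1],\Q\otimes\Oh): f(0)\in\Q\otimes1,\ f(1)\in1\otimes\Oh\}.
\]
It comes with evaluations $\ev_0:\Ph\to\Q$ and $\ev_1:\Ph\to\Oh$. We define $\Ph_n$ in the same way, with $M_n$ in place of $\Q$.

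We also need the usual Fock space description of the $\KK$-inverse of $\C\to\Oh$. Let $\Gamma$ be the full Fock space over $\ell^2(\mathbb N)$ and $q_0$ the vacuum projection. Let $\omega_+$ be the representation of $\Oh$ on $\Gamma$ by creation operators, and define a nonunital representation by $\omega_-(s_i)=\omega_+(s_i)(1-q_0)$. Then $\omega_-(1)=1-q_0$, and $\omega_+(x)-\omega_-(x)$ is compact for all $x$. The resulting class $\omega\in\KK(\Oh,\C)$ restricts to $1\in\KK(\C,\C)$.

\num\label{join}
\begin{stm}{Proposition}
There is an asymptotically multiplicative sequence of unital completely positive maps $\mu_k:\Ph\to\Zh$.
\end{stm}

\begin{prf}
The subalgebras $\Ph_{k!}$ have dense union in $\Ph$ and are ranges of conditional expectations. For coprime $n$ and $q$, the dimension drop algebra
\[
Z_{n,q}=\{f\in C([0,1],M_n\otimes M_q):f(0)\in M_n\otimes1,\ f(1)\in 1\otimes M_q\}
\]
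embeds unitally into $\Zh$ \cite{JS}. So fix $n$, a finite set $\F\subset\Ph_n$ of contractions and $\eps>0$. It is enough to find $q$ coprime to $n$ and a unital completely positive map $\Ph_n\to Z_{n,q}$ which is $O(\eps)$-multiplicative on $\F$. Put $\G=\F\cup\F^2$.

The algebra $T=\{f\in C([0,1],\Oh):f(0)\in\C\}$ is quasidiagonal \cite{Vo}, and $\Ph_n\subset M_n\otimes T$. Take a faithful unital representation of $T$ on a separable Hilbert space $H$ which is essential (its range meets the compacts trivially). There are projections $e_k\nearrow1$ of finite rank $l_k$ which asymptotically commute with it. Let $\pi$ be the associated representation of $\Ph_n$ on $\C^n\otimes H$, and let $\sigma_k$ be its compression by $1\otimes e_k$. Replacing $f$ by the function $s\mapsto f(st)$, $t\in[0,1]$, which lies in $M_n\otimes T$, gives a path of unital completely positive maps from $\ev_0^{\oplus l_k}$ to $\sigma_k$. For large $k$ they are all $\eps$-multiplicative on $\F$.

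Put $\pi_\pm=(\omega_\pm\circ\ev_1)\oplus\pi$. Write the underlying space as $\C\oplus H_-$, where $\C$ is spanned by the vacuum, and regard $\pi_-$ as a unital representation on $H_-$. By Voiculescu's theorem we may identify $H_-$ with $\C^n\otimes H$ so that $\pi_-$ and $\pi$ agree within $\eps$ on $\G$. Let $\rho_k$ be the compression of $\pi_+$ by $1\oplus(1\otimes e_k)$, a projection of rank $q=nl_k+1$. Since $\pi_+$ is a compact perturbation of $0\oplus\pi_-$, the map $\rho_k$ is $3\eps$-multiplicative on $\F$ for large $k$.

Now consider the representations
\[
1_n\otimes\pi_+\quad\text{and}\quad\ev_0\oplus(1_n\otimes\pi_-)
\]
on $\C^n\otimes(\C\oplus H_-)$. They are unital, faithful and essential, and agree modulo compacts. The class of this pair in $\KK(\Ph_n,\C)$ is $n[\ev_1]\cdot\omega-[\ev_0]$. It vanishes, because evaluation at the points of $[0,1]$ is a homotopy from $\ev_0\otimes1_\Oh$ to $1_n\otimes\ev_1$. By \cite[Theorem 3.12]{DE}, such a pair is approximately unitarily equivalent via unitaries in $1+\K$. After compressing, we find for large $k$ that $1_n\otimes\rho_k$ is unitarily equivalent, within $3\eps$ on $\G$, to $\ev_0\oplus(1_n\otimes\sigma_k)$.

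We have already connected the latter map to $\ev_0^{\oplus q}$. Adding a straight line segment and paths of unitary conjugations, we obtain a path of unital completely positive maps $\Ph_n\to M_n\otimes M_q$ from $\ev_0\otimes1_q$ to $1_n\otimes\rho_k$, all $O(\eps)$-multiplicative on $\F$. This is the required map into $Z_{n,q}$.
\end{prf}

\num\label{flip}
Let $\alpha:A\to B_\Q$ and $\beta:A\to B_\Oh$ be $*$-homomorphisms. Suppose $(u_t)_{t\in[0,1)}$ is a path of unitaries in $B_{\Q\Oh}$ with $u_0=1$, such that $\Phi_t=\Ad u_t\circ\alpha$ converges pointwise to $\Phi_1=\beta$. Then the $\Phi_t$ define a $*$-homomorphism $\Phi:A\to B\otimes\Ph$. As in \cite{Wi2}, we call such a map \emph{unitarily suspended}.

\smallskip
\begin{stm}{Lemma}
Let $\Phi$ be unitarily suspended. Let $\Phi^{(1)},\Phi^{(2)}:A\to B\otimes\Ph\otimes\Ph$ be the copies of $\Phi$ which use the first and the second factor $\Ph$. Then $\Phi^{(1)}\approx\Phi^{(2)}$.
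\end{stm}

\begin{prf}
Fix a finite set $\F$ of contractions and a small $\eps>0$. Stopping the path $(u_t)$ early and perturbing it, we obtain $T<1$, a unital subalgebra $M_n\subset\Q$ and a unitary path $(u_t)_{t\in[0,1]}$ in $B\otimes M_n\otimes\Oh$ with $u_0=1$ and $u_t=u_1$ for $t\ge T$. We also obtain contractions $\bar a\in B\otimes M_n$, $a\in\F$, such that
\[
a_t:=u_t\bar au_t^*\quad\text{satisfies}\quad\|a_t-\Phi_t(a)\|<\eps\qquad(t\in[0,1]).
\]
In particular $\|a_t-\beta(a)\|<\eps$ for $t\geq T$. Fix $T'\in(T,1)$.

We first work in $B\otimes M_n\otimes\Oh\otimes\Oh$, where superscripts $[1]$ and $[2]$ show which copy of $\Oh$ is used. Choose a unitary $g\in\Oh\otimes\Oh$ with $\|gu_1^{[1]}g^*-u_1^{[2]}\|<\eps$. Then $(u_1^{[2]})^*gu_1^{[1]}$ is within $\eps$ of $g$. Since $U(\Oh\otimes\Oh)$ is connected, there is a unitary path $(x_r)_{r\in[0,1]}$ which stays within $\eps$ of $\Oh\otimes\Oh$, with $x_r=1$ for $r\le T$ and $x_r=(u_1^{[2]})^*gu_1^{[1]}$ for $r\ge T'$. Put
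\[
y(s,t)=u_t^{[2]}\,x_{\min(s,t)}\,(u_s^{[1]})^*.
\]
Since $\bar a$ commutes with $\Oh\otimes\Oh$, we have
\begin{equation}\label{eq:y}
\|y(s,t)\,a_s^{[1]}\,y(s,t)^*-a_t^{[2]}\|\le2\eps.
\end{equation}
Moreover $y(0,t)=u_t^{[2]}$, $y(s,0)=(u_s^{[1]})^*$, and $y(s,t)=g$ if $s,t\ge T'$.

Now bring in a second copy of $M_n$. Let $y'$ and $y''$ be the copies of $y$ which use the first and the second $M_n$. Let $f\in M_n\otimes M_n$ be the flip unitary, so that $fy'=y''f$. Take a unitary path $(f_r)$ in $M_n\otimes M_n$ with $f_r=f$ for $r\le T'$ and $f_1=1$, and set
\[
w(s,t)=\begin{cases}y''(s,t)\,f_s,& s\ge t,\\ f_t\,y'(s,t),&s\le t.\end{cases}
\]
The two formulas agree on the diagonal: for $s\le T'$ because $fy'=y''f$, and for $s\ge T'$ because $g$ commutes with $f_s$. For $s=0$ the unitary $w(s,t)$ does not involve the first copy of $\Oh$, and for $s=1$ it does not involve the first copy of $M_n$. The same holds for $t=0$ and $t=1$ with the second copies. Hence $w\in B\otimes\Ph\otimes\Ph$.

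Conjugation by $f_r$ moves $a_r$ from the first copy of $M_n$ to the second. It does so exactly if $r\le T'$, and within $2\eps$ otherwise, because $\beta(a)$ does not involve $M_n$. Together with \eqref{eq:y}, this shows that $w$ carries $\Phi^{(1)}$ to $\Phi^{(2)}$ within $(\F,7\eps)$.
\end{prf}

\num
\begin{prf}[ (of Theorem \ref{thm:loc})]
(i) Let $(u_t)_{t\in[0,1)}$ implement the asymptotic equivalence. By \ref{facts}(b), $u_0$ is homotopic to a unitary $v\in B_\Q$. After prefixing this homotopy and replacing $\alpha$ by $\Ad v\circ\alpha$, we may assume that $u_0=1$. Let $\Phi$ be the resulting unitarily suspended map, and put
\[
\phi_k=(\id_B\otimes\mu_k)\circ\Phi:A\to B\otimes\Zh.
\]
These maps are asymptotically multiplicative.

Given $\F$ and $\eps$, Lemma \ref{flip} provides a unitary $w$ carrying $\Phi^{(1)}$ to $\Phi^{(2)}$ within $(\F,\eps)$. For all large $k$ and $l$, the element $(\id\otimes\mu_k\otimes\mu_l)(w)$ is close to a unitary of $B\otimes\Zh\otimes\Zh$ which carries $\phi_k^{(1)}$ to $\phi_l^{(2)}$ within $(\F,\eps)$. By the approximately inner flip we may replace $\phi_l^{(2)}$ with $\phi_l^{(1)}$. Applying a $*$-homomorphism $\Zh\otimes\Zh\to\Zh$ which nearly fixes a large finite subset of the first factor, we obtain a unitary of $B\otimes\Zh$ carrying $\phi_k$ to $\phi_l$ within $(\F,\eps)$. It follows that suitable unitary conjugates of the $\phi_k$ converge pointwise to a $*$-homomorphism $\hat\phi:A\to B\otimes\Zh$.

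With $\lambda$ as in \ref{facts}(a), put $\phi=\lambda\circ\hat\phi$, so that $\phi\otimes1_\Zh\approx\hat\phi$. Applying $\id\otimes\mu_k\otimes\ev_0$ to $w$ shows that $\hat\phi\approx\alpha$ as maps into $B\otimes\Zh\otimes\Q$. Applying $\lambda\otimes\id_\Q$ then gives $\phi\otimes1_\Q\approx\alpha$. The same argument with $\ev_1$ gives $\phi\otimes1_\Oh\approx\beta$.

(ii) As before we may assume that $u_0=1$. The isomorphisms $\Ad u_t\circ(\alpha\otimes\id_\Oh)$, together with $\beta\otimes\id_\Q$ at $t=1$, form a point-norm continuous path. Their inverses form a path of the same kind. We thus obtain an isomorphism $\Theta:A\otimes\Ph\to B\otimes\Ph$ for which $\Phi=\Theta|_{A\otimes1}$ and $\Psi=\Theta^{-1}|_{B\otimes1}$ are unitarily suspended. Construct $\phi_k,\hat\phi,\phi$ from $\Phi$ and $\psi_k,\hat\psi,\psi$ from $\Psi$ as in (i). By Lemma \ref{flip},
\[
(\Psi\otimes\id_\Ph)\circ\Phi=(\Theta^{-1}\otimes\id_\Ph)\circ\Phi^{(2)}\approx(\Theta^{-1}\otimes\id_\Ph)\circ\Phi^{(1)}=\id_A\otimes1\otimes1.
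\]
Apply $\id\otimes\mu_l\otimes\mu_k$, and let first $l$ and then $k$ tend to infinity. This yields $(\hat\psi\otimes\id_\Zh)\circ\hat\phi\approx\id_A\otimes1_\Zh\otimes1_\Zh$, whence $\psi\phi\approx\id_A$ by \ref{facts}(a). By symmetry $\phi\psi\approx\id_B$, and Elliott's intertwining argument \cite[Section 2.3]{Ro} gives $A\cong B$.
\end{prf}

\section{Rationally $\AT$ algebras}

\num\label{circle}
A circle algebra $C=\bigoplus_iM_{d_i}(C(\T))$ is generated by its constant matrix units $e^i_{jl}$ and the canonical unitaries $z_i\in p_iCp_i$, where $p_i=e^i_{11}$. For $*$-homomorphisms $\phi,\psi:C\to D$ we write $\phi\sim\psi$ if $\phi$ is homotopic to a unitary conjugate of $\psi$. Equivalently, after a conjugation they agree on the matrix units, and $\phi(z_i)$ and $\psi(z_i)$ are homotopic unitaries in their common corner. Maps which are close enough on the generators are equivalent.

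As in \cite{El}, the positive cone of $\Kk_*(D)=\Kk_0(D)\oplus\Kk_1(D)$ consists of the pairs $([p],[u])$, where $p$ is a projection over $D$ and $u$ is a unitary in the corner of $p$. We make two observations about a unital separable algebra $D$.

(a) \emph{If $D$ has real rank zero and stable rank one, the $\sim$-classes of maps $C\to D$ correspond to the positive, graded, unit preserving homomorphisms $\Kk_*(C)\to\Kk_*(D)$.} Indeed, $D$ has cancellation, \ref{facts}(b) applies to its corners, and $\Kk_*(I)\to\Kk_*(D)$ is injective for each ideal $I$ because projections and unitaries lift from $D/I$.

(b) \emph{If $D$ is $\Q$-stable, $\phi\mapsto\phi\otimes1_\Oh$ is a bijection from the $\sim$-classes of maps $C\to D$ onto the $\sim$-classes of admissible maps $C\to D_\Oh$.} By \ref{facts}(b), applied to corners, this only requires that $V(D)\to V(D_\Oh)$ be injective. Suppose $p\otimes1$ and $q\otimes1$ are equivalent. Then $p$ and $q$ generate the same ideal and have the same class in its $\Kk_0$-group. So for some $n$ we have $(n+1)[p]=[q]+n[p]$ and $(n+1)[q]=[p]+n[q]$ in $V(D)$. It follows that $2n[p]=n[p]+n[q]=2n[q]$, and hence $[p]=[q]$.

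\num\label{shift}
The next lemma is a version of a shifting argument of Phillips \cite{Ph1}.

\smallskip
\begin{stm}{Lemma}
For every $\eta>0$ there is a diagonal scalar unitary matrix $\Omega$ with the following property. If unitaries $u,v$ in a unital $C^*$-algebra are joined by a path of length at most $7$, then $u\oplus(1\otimes\Omega)$ is within $\eta$ of a unitary conjugate of $v\oplus(1\otimes\Omega)$.
\end{stm}

\begin{prf}
Take $L>21/\eta$ and put $\Lambda=\diag(e^{\pi ij/L})_{|j|\le L}$. If $h$ is self-adjoint and $\|h\|\le\pi$, then $e^{ih}\oplus\Lambda$ is within $2\pi/L$ of a conjugate of $1\oplus\Lambda$. It suffices to see this for the identity function on $[-\pi,\pi]$. There the ordered eigenvalue lists of the two logarithms differ by at most $\pi/L$, and self-adjoint matrix functions on an interval can be approximately diagonalized.

For any unitary $x$, the unitary $x\oplus x^*$ is a limit of such exponentials, since a loop in $SU(2)$ can be perturbed to avoid $-1$. Choose $u=u_0,u_1,\dots,u_L=v$ with steps of size at most $7/L$, and put $\Omega=(1\oplus\Lambda)^{\oplus2L}$. Up to conjugation and an error of $7/L$, the unitary $u\oplus\Omega$ equals
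\[
u_0\oplus(u_1^*\oplus u_1)\oplus\dots\oplus(u_L^*\oplus u_L)\oplus\Lambda^{\oplus 2L}.
\]
This is within $7/L$ of $(u_0\oplus u_0^*)\oplus\dots\oplus(u_{L-1}\oplus u_{L-1}^*)\oplus u_L\oplus\Lambda^{\oplus2L}$, which in turn is within $7/L$ of a conjugate of $v\oplus\Omega$.
\end{prf}

\num\label{model}
We say that a unitary $z\in D$ is \emph{spread} if, for arbitrarily large $L$, there are matrix units $(f_{st})_{s,t\in\mathbb Z/L}$ in $D$ such that $f_{00}$ is full and
\[
zf_{ss}=f_{ss}z=e^{2\pi is/L}f_{ss}.
\]
The $f_{ss}$ need not sum to $1$. The property is preserved by unital $*$-homomorphisms, and it implies that $z$ has spectrum $\T$ in each nonzero quotient of $D$. The following is a variant of Elliott's construction in \cite{El}.

\smallskip
\begin{stm}{Proposition}
Let $A$ be unital, separable and $\Q$-stable, with real rank zero and stable rank one. There is a unital inductive limit $A_0=\varinjlim(C_k,\iota_k)$ of circle algebras which has real rank zero and the same graded ordered $\Kk$-theory with unit as $A$, and whose canonical unitaries $z_i$ are spread in $p_iA_0p_i$. Moreover, the following hold whenever $D$ is unital, separable, and either of real rank zero or $\Oh$-stable.
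\begin{enumerate}
\item[(i)] If $\phi,\psi:A_0\to D$ satisfy $\phi|_{C_k}\sim\psi|_{C_k}$ for all $k$, then $\phi\approx\psi$.
\item[(ii)] If $\phi_k:C_k\to D$ satisfy $\phi_{k+1}\iota_k\sim\phi_k$, there is $\phi:A_0\to D$ with $\phi|_{C_k}\sim\phi_k$ for all $k$.
\end{enumerate}
\end{stm}

\begin{prf}
The graded ordered group $\Kk_*(A)$ is unperforated, and has the Riesz decomposition property \cite[Section 3]{El}. By \cite[Section 8]{El} it is the limit of a unit preserving system of $\Kk$-groups of circle algebras. We discard the summands which vanish in the limit. Since the limit is an ordered $\mathbb Q$-vector space, it is unchanged if we multiply the connecting maps by positive integers and rescale the units accordingly. So at each step we can make all nonzero $\Kk_0$-multiplicities as large as we wish.

We choose the $\iota_k$ inductively, together with finite sets $\F_k\subset C_k$ which contain the generators, satisfy $\iota_k(\F_k)\subset\F_{k+1}$, and have dense union in the limit. Given $\F_k$, choose $\eta$ so that $*$-homomorphisms on $C_k$ which agree on the matrix units, and agree within $\eta$ on the $z_i$, agree within $2^{-k}$ on $\F_k$. Take $\Omega$ from Lemma \ref{shift}. Choose $L_k\geq k$ so that the elements of $\F_k$ vary by less than $2^{-k}$ on arcs of length $2\pi/L_k$. A partial map with $\Kk_0$-multiplicity $r>0$ and $\Kk_1$-multiplicity $d$ is now defined by
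\[
f\mapsto\diag\big(f(z^{d+1}),\,f(z^{-1}),\,f(\zeta_1),\dots,f(\zeta_{r-2})\big).
\]
Here the list of points $\zeta_j\in\T$ contains two copies of the diagonal of $\Omega$ and two copies of each $L_k$-th root of unity. If $r=0$, then $d=0$ by positivity, and the partial map is zero.

By shifting along the roots of unity, one sees that the ordered eigenvalues of $\iota_k(\operatorname{Re}a)$, $a\in\F_k$, vary by at most $2^{-k}$ on each circle. Hence $A_0$ has real rank zero \cite{BBEK}.

Let $z_i\in C_k$ and $l\geq k$. In each summand of $C_l$ where the image of $p_i$ is nonzero, the image of $z_i$ is diagonal and has an entry $z^{\pm1}$. So in each such summand of $C_{l+1}$ it has every $L_l$-th root of unity as a constant entry. Choosing one entry for each root in each summand gives matrix units which show that $z_i$ is spread.

We claim that if $\phi\sim\psi$ on $C_{k+1}$, then a unitary of $D$ carries $\phi\iota_k$ to $\psi\iota_k$ within $(\F_k,2^{-k})$. We may assume that $\phi$ and $\psi$ agree on constant functions. In each summand of $C_{k+1}$, the element $\iota_k(z_i)$ is zero or has the form $u\oplus(1_2\otimes\Omega)\oplus c$, where $u=\diag(z^{d+1},z^{-1})$ and $c$ is constant. The unitaries $\phi(u)$ and $\psi(u)$ are homotopic in their corner. By \ref{facts}(c) and Lemma \ref{shift}, a unitary in the corner of $\phi\iota_k(p_i)$ conjugates $\phi\iota_k(z_i)$ to within $\eta$ of $\psi\iota_k(z_i)$. Extending these unitaries along the matrix units of $C_k$ proves the claim.

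Part (i) follows at once. For (ii), put $\chi_k=\phi_{k+1}\iota_k$. Since $\chi_{k+1}\sim\phi_{k+1}$, a unitary carries $\chi_{k+1}\iota_k$ to $\chi_k$ within $(\F_k,2^{-k})$. After successive conjugations the $\chi_k$ therefore converge to a $*$-homomorphism on $A_0$. Its restriction to $C_k$ is a limit of maps equivalent to $\phi_k$, and so is equivalent to $\phi_k$.
\end{prf}

\num\label{rational}
\begin{stm}{Corollary}
Let $A$ be a unital $\Q$-stable $\AT$ algebra of real rank zero, and let $D$ be unital, separable, $\Q$-stable and of real rank zero.
\begin{enumerate}
\item[(i)] If $\phi,\psi:A\to D$ satisfy $\phi\otimes1_\Oh\approx\psi\otimes1_\Oh$, then $\phi\approx\psi$.
\item[(ii)] If $\beta:A\to D_\Oh$ is admissible, then $\beta\approx\alpha\otimes1_\Oh$ for some $\alpha:A\to D$.
\item[(iii)] $A$ is the closure of an increasing union of unital circle subalgebras whose canonical unitaries are spread in the corresponding corners of $A$.
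\end{enumerate}
\end{stm}

\begin{prf}
Unital $\AT$ algebras of real rank zero are classified by their graded ordered $\Kk$-theory with unit \cite{El}. So $A$ is isomorphic to the algebra $A_0$ of \ref{model}, which gives (iii). Part (i) follows from \ref{circle}(b) and \ref{model}(i). For (ii), use \ref{circle}(b) to choose $\alpha_k:C_k\to D$ with $\alpha_k\otimes1\sim\beta|_{C_k}$. By the same observation $\alpha_{k+1}\iota_k\sim\alpha_k$. Now \ref{model}(ii) provides $\alpha$, and \ref{model}(i), applied to $D_\Oh$, gives $\alpha\otimes1\approx\beta$.
\end{prf}

\num\label{taf}
We turn to tracial approximation. To control all ideals at once, we measure the remainder in the central sequence algebra $F(A)=A_\infty\cap A'$ rather than by traces on $A$. Call a projection $e\in F(A)$ \emph{finite-dimensional} if there are finite-dimensional subalgebras $H_k\subset A$ such that $e$ is the class of $(1_{H_k})_k$ and $eA\subset\prod H_k/\bigoplus H_k$.

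\smallskip
\begin{stm}{Lemma}
Let $A$ be unital, separable and $\Q$-stable, with real rank zero and finite decomposition rank. For every $N$ there is a finite-dimensional projection $e\in F(A)$ with $N[1-e]\le[e]$ in $V(F(A))$.
\end{stm}

\begin{prf}
Let $n$ be the decomposition rank \cite{KW}. There are completely positive contractions $\sigma_k:A\to E_k$ and $\varphi_k:E_k\to A$ with $\varphi_k\sigma_k\to\id_A$, where $E_k=E_k^0\oplus\dots\oplus E_k^n$ is finite-dimensional and $\varphi_k^i=\varphi_k|_{E_k^i}$ has order zero. We drop the index $k$ for the induced maps $A\to\prod E_k\to A_\infty$. Since $\varphi\sigma$ is multiplicative, $\sigma(A)$ lies in the multiplicative domain of $\varphi$. With $h_i=\varphi^i(1)$, we therefore have
\begin{equation}\label{eq:h}
\textstyle\sum_ih_i=1,\qquad ah_i=\varphi^i(\sigma^i(a))\quad(a\in A).
\end{equation}

Put $\delta=1/(8n+8)$ and $c(t)=1/\max(t,\delta)$. Write $\varphi^i_k=h_{i,k}\pi_{i,k}$, where $h_{i,k}=\varphi_k^i(1)$ and $\pi_{i,k}$ is the supporting $*$-homomorphism into $A^{**}$. For each matrix block of $E_k^i$, let $b=(\varphi_k^i(e_{11})-\delta)_+$. By real rank zero there is a projection $p\in\overline{bAb}$ with $\|b-pb\|<\delta$. The formulas $e_{st}\mapsto\pi_{i,k}(e_{s1})\,p\,\pi_{i,k}(e_{1t})$ define a possibly nonunital $*$-homomorphism $\iota_{i,k}:E_k^i\to A$. With $e_{i,k}=\iota_{i,k}(1)$, we have
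\[
\iota_{i,k}(x)=\varphi_k^i(x)\,c(h_{i,k})\,e_{i,k},\qquad\|(1-e_{i,k})h_{i,k}\|\le2\delta.
\]
Let $e_i\in A_\infty$ be the class of $(e_{i,k})_k$. By \eqref{eq:h}, $ae_i=ah_ic(h_i)e_i=\iota_i(\sigma^i(a))$. Taking adjoints shows that this also equals $e_ia$. So the $e_i$ are finite-dimensional projections in $F(A)$, and
\[
\textstyle\sum_ie_i\ge\sum_ie_ih_ie_i\ge1-4(n+1)\delta=\frac12.
\]

Let $r=n+2$ and $e=\diag(e_0,\dots,e_n,0)\in M_r(F(A))$. Let $x$ be the matrix whose only nonzero column is the last one, with entries $e_i(\sum_je_j)^{-1/2}$ for $i\le n$ and a final entry $0$. Then $x^*x$ is the last diagonal matrix unit, and $xx^*\le e$ is orthogonal to it. Hence $1-e$ is unitarily conjugate to a subprojection of $1-x^*x$. There are isomorphisms $M_r(A)\to A$ under which $a\otimes1$ converges to $a$, so we can transfer these data to $F(A)$. We obtain a finite-dimensional projection $e$, a unitary $u$, and a projection $t$ of normalized trace $1-1/r$ in a unital matrix subalgebra of $F(A)$, such that $u(1-e)u^*\le t$.

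Suppose $(e,u,t)$ and $(\tilde e,\tilde u,\tilde t)$ are two such triples, where $t$ and $\tilde t$ may have any traces. Pass to a rapidly growing subsequence in the representing sequences of the second triple. We can then assume that the two triples and their matrix algebras commute, and that $\tilde ee$ lies in the sequence algebra $\prod\tilde H_k/\bigoplus\tilde H_k$ belonging to $\tilde e$. Lift $\tilde e(1-e)$ to projections in $\tilde H_k$. After conjugation by unitaries tending to $1$, the corresponding corners of $\tilde H_k$ are orthogonal to $H_k$. Thus $e+\tilde e(1-e)$ is finite-dimensional. Its complement $(1-e)(1-\tilde e)$ is conjugated under $t\tilde t$ by $u\tilde u$, and the trace of $t\tilde t$ is the product of the two traces.

By iteration we can make the trace of $t$ less than $1/(N+1)$. Then $N[1-e]\le N[t]\le[1-t]\le[e]$.
\end{prf}

\num\label{thm:AT}
\begin{stm}{Theorem}
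Let $A$ be a unital separable $C^*$-algebra with real rank zero, stable rank one and finite decomposition rank, all of whose quotients satisfy the UCT. Then $A\otimes\Q$ is an $\AT$ algebra of real rank zero.
\end{stm}

\begin{prf}
The hypotheses pass to $A\otimes\Q$, so we may assume that $A$ is $\Q$-stable. By the local characterization of $\AT$ algebras (\cite[Section 4]{El}, \cite[Section 3.2]{Ro}), it suffices to show that finite subsets of $A$ are approximately contained in quotients of circle algebras. Fix a finite set $\F\ni1$ of self-adjoint contractions and a small $\eps>0$.

\emph{Step 1: an $\AT$ subalgebra.} By \ref{circle}(a) and \ref{model}(ii) there is a $*$-homomorphism $A_0\to A$ which induces an isomorphism of graded ordered $\Kk$-theory. In both algebras the ideals $I$ correspond to the order ideals of $\Kk_0$, and $\Kk_*(I)$ is the subgroup generated by the positive elements whose even part lies in $\Kk_0(I)$. So we may regard $A_0$ as a subalgebra of $A$. The inclusion identifies the ideal lattices and is a $\Kk$-theory isomorphism on every ideal. The ideals of $A$ satisfy the UCT by the two-out-of-three property. Hence the inclusion is a $\KK$-equivalence on every ideal. By \ref{kirchberg}(b) and (c) there is a $*$-homomorphism
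\[
\rho:A\otimes\Oh\to A_0\otimes\Oh
\]
whose restriction to $A_0\otimes\Oh$ is approximately inner in $A_0\otimes\Oh$, and which is approximately inner as an endomorphism of $A\otimes\Oh$.

\emph{Step 2: a finite-dimensional map which dominates the identity.} Apply Lemma \ref{taf} with $N=1$ and take a late term of the representing sequences. We obtain a finite-dimensional subalgebra $H\subset A$ with unit $e$, and self-adjoint elements $\theta(a)\in H$ with $\theta(1)=e$ and $\|ae-\theta(a)\|<\eps$ for $a\in\F$. We also obtain a partial isometry $x$ which almost commutes with $\F$ and satisfies $x^*x=1-e$ and $xx^*\le e$. The isometry $v_0=e\otimes s_1+x\otimes s_2$ may then be assumed to satisfy $\|\theta(a)v_0-v_0a\|<\eps$.

By the isomorphism on $\Kk_0$ and cancellation, we may replace $A_0$ by a unitary conjugate and assume that $H\subset A_0$. After conjugating $\rho$ by a unitary of $A_0\otimes\Oh$, we may assume that $\rho$ fixes $H$ pointwise. Put $v=\rho(v_0)\in A_0\otimes\Oh$, and choose a unitary $u\in A\otimes\Oh$ so that
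\begin{equation}\label{eq:uv}
\|\theta(a)v-v\rho(a)\|<\eps,\qquad\|uau^*-\rho(a)\|<\eps\qquad(a\in\F).
\end{equation}

\emph{Step 3: removing $\Oh$.} For $y\in A\otimes\Oh$ write $y_\pm=(\id\otimes\omega_\pm)(y)\in A\otimes\mathcal B(\Gamma)$, with the notation of \ref{fock}. Put
\[
W=v_-+1\otimes q_0,\qquad R=1-WW^*,\qquad U=u_+(u_-+1\otimes q_0)^*.
\]
Then $W$ is an isometry in $A_0\otimes\mathcal B(\Gamma)$, we have $R\le1\otimes(1-q_0)$, and $U$ is a unitary in $1+A\otimes\K$. For $a\in\F$ set
\[
X(a)=a\otimes q_0+\theta(a)\otimes(1-q_0),\qquad Y(a)=a\otimes q_0+\rho(a)_-.
\]
By \eqref{eq:uv}, $\|X(a)W-WY(a)\|<\eps$ and $\|UY(a)U^*-\rho(a)_+\|<2\eps$. Since $X(a)$ and $Y(a)$ are self-adjoint, $X(a)$ is within $2\eps$ of $WY(a)W^*+RX(a)R$. So the unitary $WUW^*+R\in1+A\otimes\K$ conjugates $X(a)$ to within $4\eps$ of
\[
W\rho(a)_+W^*+R\,(\theta(a)\otimes1)\,R\ \in\ A_0\otimes\mathcal B(\Gamma).
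\]
Approximate this unitary by one supported on a finite-dimensional subspace of $\Gamma$ containing the vacuum, and compress to that subspace. For some $N$, we find that the elements
\[
X_N(a)=\diag(a,\theta(a),\dots,\theta(a))\in M_{N+1}(A)\qquad(a\in\F)
\]
lie within $5\eps$ of a single unitary conjugate of $M_{N+1}(A_0)$. A further conjugation by a unitary within $O(\eps)$ of $1$ makes this subalgebra contain the projection $X_N(1)$. Corners of $\AT$ algebras are $\AT$. Hence the $X_N(a)$ lie within $O(\eps)$ of a quotient $C\subset M_{N+1}(A)$ of a circle algebra, with unit $X_N(1)$.

\emph{Step 4: absorbing the copies of $\theta$.} Apply Lemma \ref{taf} with this $N$, to get a finite-dimensional projection $e'\in F(A)$. Put $x_0=1-e'$. Choose partial isometries $x_1,\dots,x_N\in F(A)$ with source $1-e'$ and orthogonal ranges under $e'$. Define a possibly nonunital $*$-homomorphism $\kappa:M_{N+1}(A)\to A_\infty$ by $\kappa((a_{jl}))=\sum x_ja_{jl}x_l^*$, and put $e''=1-\kappa(1)\in F(A)$. For $a\in\F$ we have
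\[
\kappa(X_N(a))+e''\theta(a)+e'(1-e)a(1-e)=(1-e')a+e'\big(\theta(a)+(1-e)a(1-e)\big),
\]
and this is within $2\eps$ of $a$. The three summands on the left lie in orthogonal corners whose units add up to $1$. The first two lie within $O(\eps)$ of $\kappa(C)\oplus e''H$, which is a quotient of a circle algebra. The third lies in a corner of a sequence algebra of finite-dimensional subalgebras of $A$. Circle algebras are semiprojective, so we can lift these data to $A$. Taking a late term shows that $\F$ is within $O(\eps)$ of a quotient of a circle algebra in $A$.
\end{prf}

\section{The existence and uniqueness theorem}

To use Theorem \ref{thm:loc} we must pass from approximate to asymptotic unitary equivalence in $B_{\Q\Oh}$. The obstruction consists of classes in $\Kk_*(I)\otimes\mathbb Q$, for ideals $I$ of $B$. We shall split each even class into an integral part, which can be removed in $B_\Oh$, and a small remainder, which can be removed in $B_\Q$.

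\num\label{homotopy}
Unitaries $z,w\in D$ whose commutator is smaller than a universal constant have a Bott class $\Bott(z,w)=[e(z,w)]-[1]\in\Kk_0(D)$, where $e(z,w)$ is a projection in $M_2(D)$; see \cite{EL,BEEK}. It is natural, additive in $w$ and under direct sums, and zero if $z=1$ or $w=1$. We choose the sign so that it equals $1$ for the clock and shift matrices. The following is a version of the basic homotopy lemma of \cite{BEEK}.

\smallskip
\begin{stm}{Lemma}
Let $z$ be a spread unitary in a unital separable $\Oh$-stable $C^*$-algebra $D$, and let $\eta>0$. There is $\delta>0$ such that every unitary $w\in D$ with $\|[w,z]\|<\delta$, $[w]=0$ and $\Bott(z,w)=0$ is connected to $1$ by a path of unitaries commuting with $z$ within $\eta$.
\end{stm}

\begin{prf}
Suppose $(w_n)$ is a sequence of counterexamples with $\|[w_n,z]\|\to0$, and let $w\in D_\infty$ be its class. Take a unitary $c\in\Oh$ with spectrum $\T$. The commuting pairs $(z\otimes1,w\otimes c)$ and $(z\otimes1,1\otimes c)$ define $*$-homomorphisms $C(\T^2)\to D_\infty\otimes\Oh$. Both are full, because every quotient of $D_\infty\otimes\Oh$ has the form $(D_\infty/J)\otimes\Oh$ and $z$ has spectrum $\T$ in each nonzero $D_\infty/J$.

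By \ref{facts}(c), $[w]=0$ in $\Kk_1(D_\infty)$. By \ref{facts}(d), $e(z,w_n)\oplus1$ is equivalent to $1\oplus1$ for all large $n$, so $\Bott(z,w)=0$ in $\Kk_0(D_\infty)$. The two maps thus agree on $\Kk$-theory, and hence in $\KK$. By \ref{kirchberg}(d) they are approximately unitarily equivalent.

So for large $n$ there is a unitary $x\in D\otimes\Oh$ which almost commutes with $z\otimes1$ and for which $x(1\otimes c)x^*$ is close to $w_n\otimes c$. Since $U(\Oh)$ is connected, we can connect $w_n\otimes1$ to $w_n\otimes c$, then to $x(1\otimes c)x^*$, and then to $1$, with commutators less than $\eta/2$ throughout. Applying a $*$-homomorphism $D\otimes\Oh\to D$ which nearly fixes $z$ and $w_n$ gives a contradiction.
\end{prf}

\num\label{approx}
\begin{stm}{Proposition}
Let $A$ be unital with $A_\Q$ an $\AT$ algebra of real rank zero. Let $B$ be unital, separable, $\Zh$-stable and of real rank zero. Let $\alpha:A_\Q\to B_\Q$ and $\beta:A\to B_\Oh$ be $*$-homomorphisms, and put $\beta_\Q=\beta\otimes\id_\Q$. For each finite $\F\subset A$ and $\eps>0$ there are a finite $\G\subset A_\Q$ and $\delta>0$ with the following property.

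If unitaries $U,U'\in B_{\Q\Oh}$ carry $\alpha$ to $\beta_\Q$ within $(\G,\delta)$, then there are unitaries $v\in B_\Q$ and $v'\in B_\Oh$ such that
\begin{enumerate}
\item[(i)] $\|[v,\alpha(a)]\|<\eps$ and $\|[v',\beta(a)]\|<\eps$ for $a\in\F$, and
\item[(ii)] $v'Uv$ is connected to $U'$ by a path of unitaries which carry $\alpha$ to $\beta$ within $(\F,\eps)$.
\end{enumerate}
\end{stm}

\begin{prf}
We prove this with $8\eps$ in place of $\eps$. It is enough to find $v'$ in $B_\Oh\otimes\Oh$ and the path in $E=B_{\Q\Oh}\otimes\Oh$. Indeed, we can afterwards apply a $*$-homomorphism $\Oh\otimes\Oh\to\Oh$ which nearly fixes a large finite subset of the first factor. This fixes $B_\Q$ and moves $U$, $U'$ and $\beta(\F)$ arbitrarily little.

\emph{Step 1: choice of constants.} By \ref{rational}(iii) there is a unital circle subalgebra $C\subset A_\Q$, with generators $e^i_{jl}$ and spread unitaries $z_i$, which contains $\F$ within less than $\eps$. Given a $*$-homomorphism $\gamma$ on $A_\Q$, call a unitary $w$ \emph{$\eta$-central for $\gamma$} if it commutes with all $\gamma(e^i_{jl})$ and $\|[w,\gamma(z_i)]\|<\eta$ for all $i$. Such a unitary is determined by its components $w_i=w\gamma(p_i)$, which can be prescribed independently. Choose $\eta$ so that, for any $\gamma$, the $2\eta$-central unitaries commute with $\gamma(\F)$ within $3\eps$.

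Put $D_i=\beta_\Q(p_i)E\beta_\Q(p_i)$, ignoring those $i$ for which $D_i=0$. Let $\delta_0<\eta$ satisfy Lemma \ref{homotopy} for each $\beta_\Q(z_i)\in D_i$, and be small enough for the Bott classes below to be defined and additive. Choose matrix units $f^i_{st}\in p_iA_\Q p_i$ as in the definition of a spread unitary, with $2\pi/L<\delta_0/4$. Together with the $e^i_{jl}$ they generate a finite-dimensional algebra $H$. Conjugating all these data by a unitary close to $1$, which does not affect $\eta$ or $\delta_0$, we may assume that $H\subset A\otimes M_m$ for a unital subalgebra $M_m\subset\Q$.

If $\G$ is large enough and $\delta$ small enough, we can move $U$ and $U'$ along short paths so that they conjugate $\alpha$ to $\beta_\Q$ exactly on $H$, within $\delta_0/8$ on the $z_i$, and within $\eps$ on $\F$. Then $w=U'U^*$ is $\delta_0/4$-central for $\beta_\Q$.

Let $I_i$ be the ideal of $B$ for which $\alpha(p_i)$ is full in $I_i\otimes\Q$. Then $\alpha(f^i_{00})$ is full there too, and $\beta_\Q(p_i)$ and $\beta_\Q(f^i_{00})$ generate the corresponding ideal of $E$. So we have classes
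\[
b_i=\Bott(\beta_\Q(z_i),w_i)\in\Kk_0(I_i)\otimes\mathbb Q,\qquad c_i=[w_i]\in\Kk_1(I_i)\otimes\mathbb Q.
\]

For $\gamma=\alpha$ or $\gamma=\beta_\Q$, and a projection $g\le\gamma(f^i_{00})$, define the cyclic shift
\[
S(g)=\gamma(p_i)+\sum_s\gamma(f^i_{s+1,0}-f^i_{s0})\,g\,\gamma(f^i_{0s}).
\]
This is a unitary in the corner of $\gamma(p_i)$ which commutes with $\gamma(z_i)$ within $\delta_0/4$. Its $\Kk_1$-class is zero and its Bott class is $[g]$.

\emph{Step 2: splitting the Bott classes.} We claim that there are $x_i\in\Kk_0(I_i)$ and projections $g_i^\pm\le\alpha(f^i_{00})$ in $B_\Q$ with
\begin{equation}\label{eq:split}
b_i=x_i+[g_i^+]-[g_i^-].
\end{equation}
Since $I_i$ has real rank zero, $b_i$ is a difference of two classes of the form $[q]/n$, with $q$ a projection over $I_i$. A separable algebra of real rank zero with no elementary subquotient is weakly divisible \cite[Section 5]{PR}. So for every $N$ we can write $[q]=Ny+(N+1)y'$ in $V(I_i)$. Take $N$ to be a large multiple of $n$. Then
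\[
[q]/n=(N/n)(y+y')+y'/n,
\]
and the first term is integral. As $\alpha(f^i_{00})$ is full in $I_i\otimes\Q$, we have $y'/n\le[q]/(nN)\le[\alpha(f^i_{00})]$ in $V(B_\Q)$ for large $N$. This proves \eqref{eq:split}.

\emph{Step 3: the unitary $v$.} By \ref{facts}(b) there is a unitary $t_i$ in the corner of $B_\Q$ given by $\alpha(f^i_{00})$ whose class is $c_i$. Let $v\in B_\Q$ be the unitary with components
\[
v_i=S(g_i^+)\,S(g_i^-)^*\,\big(t_i+\alpha(p_i-f^i_{00})\big).
\]
It is $\delta_0/2$-central for $\alpha$. Since $U$ conjugates $\alpha|_H$ to $\beta_\Q|_H$, the unitary $UvU^*$ has the same form with respect to $\beta_\Q$. It is therefore $\delta_0/2$-central for $\beta_\Q$, with Bott classes $b_i-x_i$ and $\Kk_1$-classes $c_i$.

\emph{Step 4: the unitary $v'$.} By \ref{facts}(d) there is a projection $g_i\le\beta_\Q(f^i_{00})$ in $B_\Oh\otimes M_m$ whose class in $\Kk_0(I_i\otimes\Oh\otimes M_m)=\Kk_0(I_i)$ is $x_i$. The unitary $y\in B_\Oh\otimes M_m$ with components $S(g_i)$ is $\delta_0/4$-central for $\beta_\Q$. Its Bott classes in $\Kk_0(I_i)\otimes\mathbb Q$ are $x_i/m$. In the additional copy of $\Oh$ put $r=\sum_{j\le m}s_js_j^*$, and let
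\[
\tilde y=y\otimes r+1\otimes(1-r)\in E.
\]
This unitary is again $\delta_0/4$-central, with Bott classes $x_i$ and trivial $\Kk_1$-classes.

The elements $s_js_l^*$, $j,l\le m$, span a second copy of $M_m$, with unit $r$. The flip of the two copies is implemented by a unitary in $U_0(M_m\otimes\Oh)$. It conjugates $\tilde y$ to
\[
v'=\sum_{j,l}y_{jl}\otimes s_js_l^*+1\otimes(1-r)\ \in\ B_\Oh\otimes\Oh,
\]
where the $y_{jl}$ are the matrix entries of $y$. Since $M_m\otimes\Oh$ commutes with $\beta(A)$, there is a path from $\tilde y$ to $v'$ which commutes with $\beta(\F)$ within $3\eps$.

\emph{Step 5: the path.} The unitary $w^*\tilde y\,UvU^*$ is $\delta_0$-central for $\beta_\Q$, and all its Bott classes and $\Kk_1$-classes vanish. By Lemma \ref{homotopy} there is a path $(w'_t)$ of $\eta$-central unitaries from $1$ to it. Then $ww'_tU$ runs from $U'$ to $\tilde yUv$ and carries $\alpha$ to $\beta$ within $(\F,4\eps)$. The path of Step 4 continues it to $v'Uv$, within $(\F,7\eps)$.
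\end{prf}

\num
\begin{prf}[ (of Theorem \ref{thm:hom})]
By Theorem \ref{thm:AT}, $A_\Q$ is an $\AT$ algebra of real rank zero under either hypothesis.

(i) Only one implication needs proof. Suppose $\phi\otimes1_\Oh\approx\psi\otimes1_\Oh$. By \ref{rational}(i), $\phi\otimes\id_\Q\approx\psi\otimes\id_\Q$ in $B_\Q$. Given $\F$ and $\eps$, apply Proposition \ref{approx} to $\alpha=\phi\otimes\id_\Q$ and $\beta=\psi\otimes1_\Oh$. We can choose $U$ in $B_\Q$ and $U'$ in $B_\Oh$. Multiplying the resulting path on the left by $v'^*$ gives a path from $Uv\in B_\Q$ to $v'^*U'\in B_\Oh$. This is a unitary in $B\otimes\Ph$ which carries $\phi\otimes1_\Ph$ to $\psi\otimes1_\Ph$ within $(\F,2\eps)$. Applying the maps $\id\otimes\mu_k$ from \ref{join}, we obtain $\phi\otimes1_\Zh\approx\psi\otimes1_\Zh$. Hence $\phi\approx\psi$.

(ii) Admissibility is clearly necessary. If $\beta$ is admissible, then so is $\beta_\Q$, and \ref{rational}(ii) provides $\alpha:A_\Q\to B_\Q$ with $\alpha\otimes1_\Oh\approx\beta_\Q$. Take finite sets $\F_k\subset A$ which increase to a dense set. Let $(\G_k,\delta_k)$ be given by \ref{approx} for $(\F_k,2^{-k})$, with $\G_k$ increasing and $\delta_k$ decreasing. Choose unitaries $U_k$ carrying $\alpha$ to $\beta_\Q$ within $(\G_k,\delta_k)$. We obtain unitaries $v_k\in B_\Q$ and $v'_k\in B_\Oh$, and a path $Y_k$ from $v'_kU_kv_k$ to $U_{k+1}$.

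Put $V_k=v_1\cdots v_{k-1}$ and $V'_k=v'_{k-1}\cdots v'_1$. By \ref{approx}(i), the pointwise limits
\[
\alpha'=\lim_k\Ad V_k\circ\alpha|_A:A\to B_\Q,\qquad\beta'=\lim_k\Ad V_k'^*\circ\beta:A\to B_\Oh
\]
exist. The path $V_{k+1}'^*Y_kV_{k+1}^*$ runs from $V_k'^*U_kV_k^*$ to $V_{k+1}'^*U_{k+1}V_{k+1}^*$. By \ref{approx}(ii), the concatenation of these paths is an asymptotic unitary equivalence between $\alpha'$ and $\beta'$. Theorem \ref{thm:loc}(i) now gives $\phi:A\to B$ with $\phi\otimes1_\Oh\approx\beta'\approx\beta$.
\end{prf}

\section{The isomorphism theorem}

\num\label{isoproof}
\begin{prf}[ (of Theorem \ref{thm:iso})]
The condition is obviously necessary. For the converse, note that the hypotheses pass to unital corners, so Theorem \ref{thm:hom} applies to maps between corners of $A$ and $B$. By \ref{kirchberg}(a) there is an isomorphism
\[
\beta:A\otimes\K\otimes\Oh\to B\otimes\K\otimes\Oh
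\]
which induces an isomorphism $\beta_*:\Kk_0(A)\to\Kk_0(B)$ of scaled ordered groups. We identify $A$ with the subalgebra $A\otimes e_{11}\otimes1$, and likewise $B$.

Let $p\in A\otimes\K$ and $q\in B\otimes\K$ be projections with $\beta_*[p]=[q]$. We claim that $\beta(p\otimes1)$ is equivalent to $q\otimes1$. Let $I\subset A$ and $J\subset B$ be ideals which correspond under $\beta$. By stable rank one, $\Kk_0(I)$ and $\Kk_0(J)$ are subgroups of $\Kk_0(A)$ and $\Kk_0(B)$, and $\beta_*$ identifies them. The quotients are stably finite, so $p$ lies over $I$ if and only if $[p]\in\Kk_0(I)$, and similarly for $q$. Thus $\beta(p\otimes1)$ and $q\otimes1$ generate the same ideal and have the same class in its $\Kk_0$-group. The claim follows from \ref{facts}(d).

Now let $p\in A$ be a projection. Since $\beta_*$ preserves the scale, we may take $q\in B$. Conjugating $\beta$ by a partial isometry from the claim gives a unital map $pAp\to qBq\otimes\Oh$, which is admissible, again by the claim. So Theorem \ref{thm:hom}(ii) provides $\phi:pAp\to qBq$ such that $\phi\otimes1$ is a pointwise limit of conjugates of $\beta|_{pAp}$ by partial isometries with source $\beta(p)$. Call any $\phi:pAp\to B$ with this property a \emph{lift} of $\beta$. In the same way, $\beta^{-1}$ has a lift on each unital corner of $B$.

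Let $\phi$ be a lift of $\beta$ on $pAp$, and let $\psi$ be a lift of $\beta^{-1}$ on a corner which contains $\phi(p)$. Then $\psi\phi\otimes1$ is a limit of conjugates of the inclusion of $pAp$ by partial isometries with source $p$. In particular $[\psi\phi(p)]=[p]$. By stable rank one we may conjugate $\psi$ so that $\psi\phi(p)=p$. Then $\psi\phi\otimes1\approx\id\otimes1$ in $pAp\otimes\Oh$, and so $\psi\phi\approx\id_{pAp}$ by Theorem \ref{thm:hom}(i). After another conjugation of $\psi$, the map $\psi\phi$ is as close to the identity as we wish on a given finite set.

Since $A$ and $B$ have approximate units of projections, we can repeat this step, alternating between $\beta$ and $\beta^{-1}$, along increasing sequences of corners with dense union. The result is an approximate intertwining, and $A\cong B$ by \cite[Section 2.3]{Ro}.
\end{prf}

\num\label{cor:classes}
Finite decomposition rank and the UCT were used only to make $A\otimes\Q$ and $B\otimes\Q$ into $\AT$ algebras. This yields the cases mentioned in the introduction.

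\smallskip
\begin{stm}{Corollary}
Let $A$ and $B$ be separable $\Zh$-stable $C^*$-algebras with real rank zero and stable rank one. The conclusion of Theorem \ref{thm:iso} holds if each of them satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] its tensor product with $\Q$ is an $\AT$ algebra;
\item[(b)] it is approximately subhomogeneous;
\item[(c)] it is nuclear, has finitely many ideals, and all its quotients satisfy the UCT.
\end{enumerate}
\end{stm}

\begin{prf}
Condition (a) passes to corners, so the argument of \ref{isoproof} applies unchanged. We show that (b) and (c) each imply (a).

Under (b), the decomposition rank is at most two \cite{ENST}. The quotients are approximately subhomogeneous, and hence satisfy the UCT. Theorem \ref{thm:AT} applies to each unital corner, and (a) follows from the local characterization of $\AT$ algebras.

Under (c), the unital corners of the simple subquotients are finite, nuclear and $\Zh$-stable and satisfy the UCT. They therefore have finite decomposition rank \cite{CETWW,TWW}. By Theorem \ref{thm:AT}, the simple subquotients become $\AT$ after tensoring with $\Q$. An extension of $\AT$ algebras of real rank zero is $\AT$ whenever it has real rank zero and stable rank one \cite{LR}. So (a) follows by induction on the number of ideals.
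\end{prf}

\begin{thebibliography}{99}

\bibitem{AL} Q. An and Z. Liu, \emph{Total Cuntz semigroup, extension, and Elliott conjecture with real rank zero}, Proc. London Math. Soc. 128 (2024).

\bibitem{BBEK} B. Blackadar, O. Bratteli, G. A. Elliott and A. Kumjian, \emph{Reduction of real rank in inductive limits of $C^*$-algebras}, Math. Ann. 292 (1992).

\bibitem{BEEK} O. Bratteli, G. A. Elliott, D. E. Evans and A. Kishimoto, \emph{Homotopy of a pair of approximately commuting unitaries in a simple $C^*$-algebra}, J. Funct. Anal. 160 (1998).

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. 224 (2021).

\bibitem{Cu} J. Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. 113 (1981).

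\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary equivalence in $KK$-theory}, $K$-Theory 23 (2001).

\bibitem{DG} M. Dadarlat and G. Gong, \emph{A classification result for approximately homogeneous $C^*$-algebras of real rank zero}, Geom. Funct. Anal. 7 (1997).

\bibitem{DM} M. Dadarlat and R. Meyer, \emph{$E$-theory for $C^*$-algebras over topological spaces}, J. Funct. Anal. 263 (2012).

\bibitem{El} G. A. Elliott, \emph{On the classification of $C^*$-algebras of real rank zero}, J. Reine Angew. Math. 443 (1993).

\bibitem{ENST} G. A. Elliott, Z. Niu, L. Santiago and A. Tikuisis, \emph{Decomposition rank of approximately subhomogeneous $C^*$-algebras}, Forum Math. 32 (2020).

\bibitem{EL} R. Exel and T. A. Loring, \emph{Invariants of almost commuting unitaries}, J. Funct. Anal. 95 (1991).

\bibitem{Ga1} J. Gabe, \emph{Classification of $\mathcal O_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. 293 (2024).

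\bibitem{Ga2} J. Gabe, \emph{Lifting theorems for completely positive maps}, J. Noncommut. Geom. 16 (2022).

\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless $C^*$-algebra}, Amer. J. Math. 121 (1999).

\bibitem{Ki} E. Kirchberg, \emph{Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren}, in: $C^*$-algebras (M\"unster, 1999), Springer, 2000.

\bibitem{KW} E. Kirchberg and W. Winter, \emph{Covering dimension and quasidiagonality}, Internat. J. Math. 15 (2004).

\bibitem{Lin1} H. Lin, \emph{Exponential rank of $C^*$-algebras with real rank zero and the Brown--Pedersen conjectures}, J. Funct. Anal. 114 (1993).

\bibitem{Lin2} H. Lin, \emph{Classification of simple $C^*$-algebras of tracial topological rank zero}, Duke Math. J. 125 (2004).

\bibitem{LR} H. Lin and M. R{\o}rdam, \emph{Extensions of inductive limits of circle algebras}, J. London Math. Soc. 51 (1995).

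\bibitem{NW} P. W. Ng and W. Winter, \emph{Commutative $C^*$-subalgebras of simple stably finite $C^*$-algebras with real rank zero}, Indiana Univ. Math. J. 57 (2008).

\bibitem{PR} F. Perera and M. R{\o}rdam, \emph{AF-embeddings into $C^*$-algebras of real rank zero}, J. Funct. Anal. 217 (2004).

\bibitem{Ph1} N. C. Phillips, \emph{Approximation by unitaries with finite spectrum in purely infinite $C^*$-algebras}, J. Funct. Anal. 120 (1994).

\bibitem{Ph2} N. C. Phillips, \emph{Real rank and exponential length of tensor products with $\mathcal O_\infty$}, J. Operator Theory 47 (2002).

\bibitem{RT} L. Robert and A. Tikuisis, \emph{Nuclear dimension and $\mathcal Z$-stability of non-simple $C^*$-algebras}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{Ro} M. R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{Sch} C. Schafhauser, \emph{On the AF embedding problem}, arXiv:2611.27471.

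\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017).

\bibitem{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{Vo} D. Voiculescu, \emph{A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. 62 (1991).

\bibitem{Wi1} W. Winter, \emph{On topologically finite-dimensional simple $C^*$-algebras}, Math. Ann. 332 (2005).

\bibitem{Wi2} W. Winter, \emph{Localizing the Elliott conjecture at strongly self-absorbing $C^*$-algebras}, J. Reine Angew. Math. 692 (2014).

\end{thebibliography}

\end{document}
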